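\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp gap for gradient regularity]{The sharp gap for gradient regularity of parabolic double-phase equations}
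\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent $q_*$ at which regularity breaks down for degenerate parabolic double-phase equations with a H\"older continuous coefficient. Let $p>n$. If $q<q_*$, every weak solution has a H\"older continuous spatial gradient. If $q>q_*$, bounded weak solutions may be discontinuous and need not be determined by their boundary values. The exponent $q_*$ lies strictly between $p+\alpha$ and the elliptic threshold $p+\alpha(p-1)/(n-1)$.
\end{abstract}

\keywords{Parabolic double-phase equations, gradient regularity, sharp gap bound}
\subjclass[2020]{35K65, 35K92, 35B65, 35A02}
\maketitle

\section{Introduction}
We study the regularity of weak solutions $u=u(z)=u(x,t)$ of the parabolic double-phase equation
\begin{equation}\label{eq}
u_t-\dv\bigl(|\na u|^{p-2}\na u+a(z)|\na u|^{q-2}\na u\bigr)=f
\end{equation}
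in $\Omega_T=\Omega\times(0,T)$, where $\Omega\subset\RR^n$ is a bounded open set, $n\ge2$, $2\le p<q$ and $f$ is bounded. The coefficient $a\ge0$ may vanish, and the usual assumption is $a\in C^{\alpha,\alpha/2}(\Omega_T)$. Kim, Kinnunen and Moring \cite{KKM} and Kim, Kinnunen and S\"arki\"o \cite{KKS} proved higher integrability, energy estimates and uniqueness for $q\le p+\frac{2\alpha}{n+2}$. The optimal range of $q$ was left open in \cite{KKS}.

We find this range, up to its endpoint, for the H\"older continuity of the gradient. For $p>n$ it is
\begin{equation}\label{range}
(q-p)\Bigl(n+1-\frac{2n}{q-\alpha}\Bigr)<\alpha(p-1).
\end{equation}
Under this condition every weak solution of finite energy has a H\"older continuous gradient, see Theorem~\ref{main1}. If the opposite strict inequality holds, bounded weak solutions can be discontinuous and uniqueness fails, see Theorem~\ref{main2}. The admissible gap $q-p$ grows like $\alpha p/(n+1)$ as $p\to\infty$, while in the elliptic theory it grows like $\alpha p/(n-1)$. For $p\le n$ the same proof gives regularity of bounded solutions when $q<p+\alpha$.

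Condition \eqref{range} compares two fluxes. Suppose that $|\na u|$ has a large maximum $\la$. Then $a$ can be frozen in space at the scale $r=\la^{-(q-p)/\alpha}$, and in time at the scale $\tau=r^2$. A ball of radius $r$ around the maximum point carries the flux $\la^{p-1}r^{n-1}$. On the other hand, near the zero set of $a$, diffusion covers at most the distance $L=\tau^{1/(q-\alpha)}$ in time $\tau$. So a bounded solution sustains at most the flux $L^n/\tau$ on average over this time. The first flux exceeds the second exactly when \eqref{range} holds.

The difficulty is that the gradient may stay large only for a time much shorter than $\tau$. Our main estimate, Lemma~\ref{lem_diss}, shows that the flux cannot concentrate in time. It measures the flux by the dissipation of the $L^m$-norm with $m$ close to $1$, and it uses no spatial regularity of $a$. To pass from this a priori estimate to arbitrary weak solutions, we replace the Lipschitz truncation of \cite{KKS} by Lipschitz solutions of forward and backward equations. In the counterexample, mass crosses a jump of the solution in short bursts, through a sequence of fractal gates that open and close.

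The elliptic regularity theory is due to Colombo and Mingione \cite{CM1,CM2}, see also \cite{BCM}, and counterexamples were given in \cite{ELM,FMM,BDS}. Smooth functions are dense in all the elliptic energy spaces exactly when $q\le p+\alpha\max\{1,\frac{p-1}{n-1}\}$, by Balci, Diening and Surnachev \cite{BDS} and H\"ast\"o and Ok \cite{HO}. For bounded parabolic solutions and $q\le p+\alpha$, H\"older continuity was proved in \cite{KMS} and higher integrability in \cite{CGK,KO1}. Lipschitz bounds for Lipschitz coefficients and $q\le p+1$ are in \cite{SS1}, and coefficients depending only on time are treated in \cite{Oh2}. The closest works beyond $p+\alpha$ are those of Sen and Siltakoski \cite{SS2} and Oh \cite{Oh1}. They obtain higher integrability for solutions that are assumed to be H\"older continuous. We use the Schauder estimates of Antonini \cite{Ant} at small scales. The spatial shape of our gates comes from \cite{FMM,BDS}, and the two solutions in the counterexample are analogous to the $H$- and $W$-solutions of Alkhutov and Zhikov \cite{AZ}.

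\section{Notation and main results}

\subsection{Notation}
We write $Q_{r,s}(z_0)=B_r(x_0)\times(t_0-s,t_0+s)$ and $Q_r=Q_{r,r^2}(0)$. We allow additional time regularity of the coefficient. Throughout, $0<\alpha\le1$, $\alpha/2\le\beta\le1$, and there is a constant $[a]\ge1$ with
\begin{equation}\label{coef}
0\le a\le[a],\qquad |a(x,t)-a(y,s)|\le[a]\bigl(|x-y|^\alpha+|t-s|^\beta\bigr).
\end{equation}
We set $\delta=q-p$ and
\[
H(z,s)=s^p+a(z)s^q,\qquad A(z,\xi)=|\xi|^{p-2}\xi+a(z)|\xi|^{q-2}\xi,
\]
where $\xi$ is a vector or a scalar. For $k\ge2$ and $S=|\xi_1|+|\xi_2|$ we recall that
\begin{equation}\label{mono}
\begin{split}
(|\xi_2|^{k-2}\xi_2-|\xi_1|^{k-2}\xi_1)\cdot(\xi_2-\xi_1)&\ge c^{-1}S^{k-2}|\xi_2-\xi_1|^2,\\
\bigl||\xi_2|^{k-2}\xi_2-|\xi_1|^{k-2}\xi_1\bigr|&\le cS^{k-2}|\xi_2-\xi_1|.
\end{split}
\end{equation}

\subsection{Main results}
We use the notion of solution from \cite{KKS}. It does not require $\na u\in L^q$.

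\begin{definition}
A function $u\in C(0,T;L^2(\Omega))\cap L^1(0,T;W^{1,1}(\Omega))$ with $H(z,|u|)+H(z,|\na u|)\in L^1(\Omega_T)$ is a weak solution if \eqref{eq} holds in the sense of distributions. It is called regular if $u$ and $\na u$ are continuous.
\end{definition}

For $p\le n$ let $q_*=p+\alpha$. For $p>n$ consider
\[
\Gamma(q)=(q-p)\Bigl(\frac{n-1}{\alpha}+\frac1\beta\Bigl(1-\frac{n}{q-\alpha}\Bigr)\Bigr).
\]
This function is strictly increasing for $q\ge p+\alpha$, and $\Gamma(p+\alpha)<p-1$ because $\beta p>\alpha$. We let $q_*$ be the solution of $\Gamma(q_*)=p-1$ in this interval. Then
\begin{equation}\label{between}
p+\alpha<q_*<p+\alpha\frac{p-1}{n-1}<\frac{p(n+2)}{n}\qquad\text{for }p>n.
\end{equation}
For $p>n$ and $\beta=\alpha/2$ the condition $q<q_*$ is \eqref{range}.

\begin{theorem}\label{main1}
Let $q<q_*$, and let $u$ be a weak solution of \eqref{eq} with $f\in L^\infty(\Omega_T)$. If $q>p(n+2)/n$, which can happen only for $p<n/2$, assume also that $u$ is locally bounded. Then $u$ is regular and
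\[
\na u\in C^{\gamma,\gamma/2}_{\rm loc}(\Omega_T)\quad\text{for some }\gamma=\gamma(n,p,q,\alpha)>0.
\]
Moreover, the estimate \eqref{lip} below holds in every open set $U\Subset\Omega_T$.
\end{theorem}

\begin{theorem}\label{main2}
Let $p>n$ and $q>q_*$. There exist a cube $\Omega$, a time $T>0$, a coefficient $a$ satisfying \eqref{coef} and a Lipschitz function $g=g(x)$ with the following property. Equation \eqref{eq} with $f=0$ has two different bounded weak solutions $u\in C([0,T];L^2(\Omega))$ satisfying
\begin{equation}\label{data}
u(\cdot,0)=g,\qquad u-g\in L^p(0,T;W^{1,p}_0(\Omega)).
\end{equation}
One of them has no continuous representative in $\Omega_T$, and its gradient is not in $L^q_{\rm loc}(\Omega_T)$.
\end{theorem}

\begin{remark}
For $q_*<q\le p+\alpha\frac{p-1}{n-1}$ no time slice has a Lavrentiev gap, by \cite{HO}. In this range Theorem~\ref{main2} is thus a purely parabolic phenomenon. We do not settle the endpoint $q=q_*$.
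\end{remark}

The only regularity result that we import is the following special case of \cite[Theorem~1.1]{Ant}.

\begin{theorem}\label{schauder}
Let $g\in C^1(0,\infty)$ be positive, with $g(1)=1$ and $0\le sg'(s)\le(q-2)g(s)$. Let $\mathcal B(z,\xi)$ be a Carath\'eodory vector field, of class $C^1$ in $\xi\ne0$, with $\mathcal B(z,0)=0$ and
\begin{gather*}
\pa_\xi\mathcal B(z,\xi)\zeta\cdot\zeta\ge C^{-1}g(|\xi|)|\zeta|^2,\qquad|\pa_\xi\mathcal B(z,\xi)|\le Cg(|\xi|),\\
|\mathcal B(x,t,\xi)-\mathcal B(y,t,\xi)|\le C(1+g(|\xi|)|\xi|)|x-y|^{\alpha/2}.
\end{gather*}
Let $u$ be a weak solution of $u_t-\dv\mathcal B(z,\na u)=f$ in $Q_1$ with $g(|\na u|)|\na u|^2\in L^1$ and $|u|+|f|\le C$. Then $u$ is continuous and $\|\na u\|_{C^{\gamma,\gamma/2}(Q_{1/2})}\le c$, where $c$ and $\gamma>0$ depend only on $n,q,\alpha,C$.
\end{theorem}

\section{A priori estimate}
The goal of this section is the following bound.

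\begin{proposition}\label{apriori}
Let $q<q_*$. Let $u$ be a regular solution in a neighborhood of the closure of a bounded open set $U\subset\RR^{n+1}$, with $|u|,|f|\le M$ in $U$. Then
\begin{equation}\label{lip}
|\na u(z)|\le c\min\{1,\dist(z,\pa U)\}^{-q/\delta}\quad\text{for }z\in U,
\end{equation}
where $c=c(n,p,q,\alpha,\beta,[a],M)$.
\end{proposition}

For a regular solution $\na u$ and $A(z,\na u)$ are locally bounded. The chain rules used in this section therefore follow by mollification in space.

\subsection{Estimate at small scales}

\begin{lemma}\label{lem_small}
There exist positive constants $\ep_1,\gamma,c$, depending only on $n,p,q,\alpha$, with the following property. Let $0<\rho\le1\le\la$ and $s=\rho^2\la^2/H(z_0,\la)$. Let $u$ be a regular solution with $|\na u|,|f|\le\la$ in $Q_{\rho,s}(z_0)$. If
\begin{equation}\label{freeze}
[a]\rho^\alpha\le\ep_1(\la^{-\delta}+a(z_0)),
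\end{equation}
then for $0<\theta\le\frac12$ we have
\[
\osc_{Q_{\rho,s}(z_0)}u\le c\la\rho,\qquad\osc_{Q_{\theta\rho,\theta^2s}(z_0)}\na u\le c\theta^\gamma\la.
\]
\end{lemma}

\begin{proof}
The function $v(x,t)=(u(x_0+\rho x,t_0+st)-u(z_0))/(\la\rho)$ satisfies $|\na v|\le1$ and
\[
v_t-\dv\bigl(g(|\na v|)\na v+e(z)|\na v|^{q-2}\na v\bigr)=\tilde f\quad\text{in }Q_1,
\]
where $|\tilde f|\le1$ and
\[
g(\sigma)=\frac{\la^p\sigma^{p-2}+a(z_0)\la^q\sigma^{q-2}}{H(z_0,\la)},\qquad e(x,t)=\frac{a(x_0+\rho x,t_0+st)-a(z_0)}{\la^{-\delta}+a(z_0)}.
\]
Since $s^\beta\le\rho^{2\beta}\le\rho^\alpha$, both $|e|$ and its spatial $C^\alpha$-seminorm are at most $2\ep_1$. By the equation, a fixed smooth spatial average of $v$ is Lipschitz in time with a universal constant. Hence $|v|\le c$.

Multiplying $e(z)|\xi|^{q-2}\xi$ by a cutoff function that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$ does not change the equation for $v$. The $\xi$-derivative of this product is at most $c\ep_1g(|\xi|)$, because $g(\sigma)\ge2^{-\delta}\sigma^{q-2}$ for $\sigma\le2$. For small $\ep_1$, Theorem~\ref{schauder} applies and gives the claim.
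\end{proof}

\subsection{Estimate for the dissipation}
Fix $1<m<2$ and $0<L,\omega\le1$, and write $\jb{y}=(\omega^2+y^2)^{1/2}$. Let $\eta\in C_0^\infty(B_L(x_0))$ satisfy $0\le\eta\le1$, $\eta=1$ in $B_{L/2}(x_0)$ and $|\na\eta|\le4/L$. We define
\[
\cD(t)=\int\jb{u}^{m-2}H(z,|\na u|)\eta^q\,dx.
\]
The essential point of the next lemma is that $c_0$ is independent of $K$ and $\omega$. Its first two steps are an integral relative of Bernstein estimates for the time derivative, compare \cite{LLYZ}.

\begin{lemma}\label{lem_diss}
Let $u$ be a regular solution in a neighborhood of $Q=\overline{B_L(x_0)}\times[t_0-s,t_0]$, with $|u|,|f|\le2M$ and $|\na u|\le\la$ in $Q$. Let $K\ge2$ and assume that $[a]s^\beta\la^\delta\le1/K$. Then
\[
\fint_{t_0-s/K}^{t_0}\cD\,dt\le c_0\fint_{t_0-s}^{t_0}\cD\,dt+c_K\Phi,\qquad\Phi=L^n\sup_{z\in Q}H(z,1/L),
\]
where $c_0=c_0(n,p,q,m)\ge2$, and $c_K$ depends in addition on $K$ and $M$.
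\end{lemma}

\begin{proof}
We may assume that $t_0=s$. Constants $c$ and $c_K$ have the dependencies of $c_0$ and $c_K$ in the statement. Let $h=s/K$, $\cE=\cD+c_K\Phi$ with a sufficiently large $c_K$, and $\bar\cE=\fint_0^s\cE\,dt$. For $y,w\in\RR$ let
\[
\Theta=(\jb{y}^2+w^2)^{1/2},\qquad\Psi(y,w)=\Theta^m-\jb{y}^m.
\]
Direct computation gives
\begin{equation}\label{Psi}
\begin{gathered}
\tfrac m2\Theta^{m-2}w^2\le\Psi\le\Theta^{m-2}w^2,\qquad\Psi_w=m\Theta^{m-2}w,\qquad|\Psi_y|\le c\jb{y}^{m-1},\\
\Psi_{ww}\ge m(m-1)\Theta^{m-2},\qquad|\Psi_{ww}|+|\Psi_{yw}|\le c\Theta^{m-2},\qquad|\Psi_{yy}|\le c\jb{y}^{m-2}.
\end{gathered}
\end{equation}
Terms containing $\na\eta$ will be handled by Young's inequality in the form
\begin{equation}\label{cut}
\Theta^{m-2}\frac{H(z,S)}{S^i}(\Theta|\na\eta|)^i\eta^{q-i}\le\ep\,\Theta^{m-2}H(z,S)\eta^q+c_K(\ep)H(z,1/L).
\end{equation}
It holds for $i\in\{1,2\}$, $S,\ep>0$ and every number $0<\Theta\le c_K$, because $\eta^{q-i}\le\eta^{q(k-i)/k}$ for $k\in\{p,q\}$. All integrals containing $f$ below are bounded by $c_KL^n\le c_K\Phi$.

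\textit{Step 1: Two differential inequalities.} For $0\le t_1\le t_2\le s$, let $u_i$, $A_i$, $f_i$ and $\cE_i$ be the values of $u$, $A(z,\na u)$, $f$ and $\cE$ at time $t_i$. Let
\[
w=K(u_2-u_1),\qquad S=|\na u_1|+|\na u_2|,\qquad W=S^{p-2}+a(x,s)S^{q-2}.
\]
With $\Psi$ and $\Theta$ evaluated at $(u_1,w)$, define
\[
X(t_1,t_2)=\int\Psi\eta^q\,dx,\qquad Y(t_1,t_2)=\int\Theta^{m-2}W|\na w|^2\eta^q\,dx.
\]
By the assumption on $s$, the values of $H(x,t,\sigma)$ at different times are comparable when $\sigma\le2\la$. Also $\jb{u_1},\jb{u_2}\le2\Theta$. Therefore
\begin{equation}\label{WS}
|A_i|\le cWS,\qquad\int\Theta^{m-2}WS^2\eta^q\,dx\le c(\cE_1+\cE_2).
\end{equation}
The equation at time $t_2$ gives
\[
\pa_{t_2}X=K\int\bigl(-A_2\cdot\na(\Psi_w\eta^q)+f_2\Psi_w\eta^q\bigr)\,dx.
\]
By \eqref{Psi}--\eqref{WS} and the Cauchy--Schwarz inequality,
\begin{equation}\label{ode1}
|\pa_{t_2}X|\le cK\bigl((\cE_1+\cE_2)^{1/2}Y^{1/2}+\cE_1+\cE_2\bigr).
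\end{equation}

Next let $E=K(A_2-A_1)$. Replacing $a(x,t_i)$ by $a(x,s)$ changes $KA_i$ by at most $|\na u_i|^{p-1}\le WS$. Hence \eqref{mono} gives
\[
|E|\le cW(|\na w|+S),\qquad E\cdot\na w\ge c^{-1}W|\na w|^2-cWS^2.
\]
With $t_1=t$ and $t_2=t+\sigma$ we have
\[
\frac{d}{dt}X(t,t+\sigma)=\int\bigl(-A_1\cdot\na(\Psi_y\eta^q)-E\cdot\na(\Psi_w\eta^q)+(f_1\Psi_y+K(f_2-f_1)\Psi_w)\eta^q\bigr)\,dx.
\]
The terms with second derivatives of $\Psi$ satisfy
\begin{align*}
-\Psi_{ww}E\cdot\na w&\le\Theta^{m-2}W(-c^{-1}|\na w|^2+cS^2),\\
|\Psi_{yw}|(|A_1||\na w|+|E||\na u_1|)&\le c\Theta^{m-2}W(S|\na w|+S^2),\\
|\Psi_{yy}|\,A_1\cdot\na u_1&\le c\jb{u_1}^{m-2}H(x,t_1,|\na u_1|).
\end{align*}
For $\Psi_yA_1\cdot\na\eta^q$ we use \eqref{cut} with $i=1$ and with $\jb{u_1}$, $|\na u_1|$ in place of $\Theta$, $S$. Finally,
\[
|\Psi_wE\cdot\na\eta^q|\le\ep\,\Theta^{m-2}W(|\na w|^2+S^2)\eta^q+c(\ep)\Theta^{m-2}W(\Theta|\na\eta|)^2\eta^{q-2},
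\]
and \eqref{cut} with $i=2$ applies to the last term. After absorbing the terms with $\na w$ we obtain
\begin{equation}\label{ode2}
\frac{d}{dt}X(t,t+\sigma)+c^{-1}Y(t,t+\sigma)\le c\bigl(\cE(t)+\cE(t+\sigma)\bigr).
\end{equation}

\textit{Step 2: The increment over time $h$.} Let
\[
Y_*=\sup_{0<\sigma\le h}\int_0^{s-h}(t/s)^2\,Y(t,t+\sigma)\,dt.
\]
This is finite since $\na u$ is bounded. We integrate \eqref{ode1}, using $X(t,t)=0$ and $Kh=s$. For $\sigma\le h$ this gives
\[
\frac1s\int_0^{s-h}\frac ts\,X(t,t+\sigma)\,dt\le c(s\bar\cE Y_*)^{1/2}+cs\bar\cE.
\]
Now multiply \eqref{ode2} by $(t/s)^2$ and integrate over $(0,s-h)$. Since $h\le s/2$, we get
\[
X(s-h,s)+Y_*\le c(s\bar\cE Y_*)^{1/2}+cs\bar\cE.
\]
By Young's inequality,
\begin{equation}\label{incr}
X(s-h,s)\le cs\bar\cE.
\end{equation}

\textit{Step 3: Comparison with a good time.} Choose $t_*\in(0,s/2)$ with $\cE(t_*)\le2\bar\cE$, and let $u_*=u(\cdot,t_*)$. Inequality \eqref{ode1} also holds when $K$ is replaced by $1$ in the definition of $w$, and then $Y\le c(\cE_1+\cE_2)$ by \eqref{WS}. Integration from $t_*$ to $s-h$ gives
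\begin{equation}\label{good}
\int\Psi\bigl(u_*,u(\cdot,s-h)-u_*\bigr)\eta^q\,dx\le cs\bar\cE.
\end{equation}

Fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$, and let
\[
\Xi(y_*,y)=\jb{y}^m\chi\bigl(\jb{y}/\jb{y_*}\bigr)+C_0\Psi(y_*,y-y_*).
\]
If $C_0=C_0(m)$ is large, then with $\Theta=\jb{y_*}+|y-y_*|$ we have
\begin{equation}\label{Xi}
\Xi_{yy}\ge c^{-1}\jb{y}^{m-2},\qquad|\Xi_{yy_*}|\le c\Theta^{m-2},\qquad|\Xi_y|\le c\Theta^{m-2}|y-y_*|.
\end{equation}
Indeed, where $\jb{y}<\jb{y_*}/4$ the first summand is $\jb{y}^m$. Elsewhere $\Theta$ is comparable to $\jb{y}$, and the second derivatives of the first summand are at most $c\Theta^{m-2}$. Together with \eqref{Psi} this proves the first two bounds. The third holds because $|y-y_*|\ge\jb{y_*}/2\ge\jb{y}$ on the support of the first summand.

We test the equation with $\Xi_y(u_*,u)\eta^q$. Since $\Theta\ge\max\{\jb{u},\jb{u_*}\}$, Young's inequality gives
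\[
|\Xi_{yy_*}||A(z,\na u)||\na u_*|\le\ep\jb{u}^{m-2}H(z,|\na u|)+c(\ep)\jb{u_*}^{m-2}H(x,t_*,|\na u_*|).
\]
With \eqref{cut} and \eqref{Xi} we arrive at
\begin{equation}\label{ode3}
\frac{d}{dt}\int\Xi(u_*,u)\eta^q\,dx+c^{-1}\cD(t)\le c\bar\cE.
\end{equation}

Let $u_1=u(\cdot,s-h)$, $u_2=u(\cdot,s)$, $w=K(u_2-u_1)$ and $e=\max\{|u_1-u_*|,|w|\}$. Every $y$ between $u_1$ and $u_2$ satisfies $|y-u_*|\le2e$, and $\sigma\mapsto(\jb{u_*}+\sigma)^{m-2}\sigma$ is increasing. Hence \eqref{Xi} and \eqref{Psi} give
\[
K|\Xi(u_*,u_2)-\Xi(u_*,u_1)|\le c(\jb{u_*}+e)^{m-2}e^2\le c\Psi(u_*,u_1-u_*)+c\Psi(u_1,w).
\]
In the case $e=|w|$ we used $\jb{u_1}+e\le2(\jb{u_*}+e)$. Averaging \eqref{ode3} over $(s-h,s)$ and using \eqref{incr} and \eqref{good}, we conclude that
\[
\fint_{s-h}^s\cD\,dt\le c\bar\cE+\frac{c}{Kh}s\bar\cE\le c\bar\cE.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
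Let $d(z)=\min\{1,\dist(z,\pa U)\}$ and $\nu=q/\delta$. Let $z_0$ maximize $d^\nu|\na u|$ over $\overline U$, and set $\la=2^\nu|\na u(z_0)|$. We may assume that $d(z_0)^\nu\la\ge1$, and it suffices to prove $\la\le c$. So we may assume that $\la$ is large. By maximality, $|\na u|\le\la$ in the Euclidean ball with center $z_0$ and radius $\frac12\la^{-\delta/q}$. After subtracting a constant we have $u(z_0)=0$ and $|u|\le2M$.

Let $\ep\le\min\{1,\ep_1/[a]\}$ be a constant to be fixed below, and define
\[
r=(\ep\la^{-\delta})^{1/\alpha},\qquad\tau=(\ep\la^{-\delta})^{1/\beta},\qquad L=\tau^{1/(q-\alpha)}.
\]
These numbers are $o(\la^{-\delta/q})$, so all cylinders below lie in the ball just mentioned. Suppose that $\rho\in\{r,L\}$ satisfies \eqref{freeze}, as $\rho=r$ always does. By Lemma~\ref{lem_small} there is $\theta=\theta(n,p,q,\alpha)\in(0,\frac12]$ such that
\begin{equation}\label{nondeg}
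|u|\le c\la\rho\quad\text{and}\quad|\na u-\na u(z_0)|\le\tfrac12|\na u(z_0)|\quad\text{in }Q_{\theta\rho,\theta^2s}(z_0),
\end{equation}
where $s=\rho^2\la^2/H(z_0,\la)$. Integration in the direction of $\na u(z_0)$ gives $\la\rho\le cM$. If $\delta<\alpha$, the choice $\rho=r$ proves that $\la\le c$.

It remains to treat $p+\alpha\le q<q_*$. Then $p>n$ and $\Gamma(q)<p-1$, so
\[
\frac\delta\beta\cdot\frac{q-\alpha-n}{q-\alpha}<p-1-\frac{(n-1)\delta}{\alpha}\le p-n\le q-\alpha-n.
\]
Thus $\alpha\le\delta<\beta(q-\alpha)$. In particular $r\le L$, $\tau^\beta\le L^\alpha$, and $\la L$ is a constant times a positive power of $\la$. If $\rho=L$ satisfies \eqref{freeze}, then $\la L\le cM$ and we are done. Otherwise $a\le cL^\alpha$ in $B_L(x_0)\times(t_0-\tau,t_0)$, and on this cylinder
\[
\Phi\le cL^{n+\alpha-q}=cL^n/\tau.
\]

Set $C=q+3\delta/\alpha+\delta/\beta$. We choose in turn $m\in(1,2)$, $K\ge2$ and $\ep$ so that
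\[
C(m-1)<p-1-\Gamma(q),\qquad K^{m-1}\ge c_0,\qquad[a]\ep\le1/K.
\]
Let $\omega=\la r\le1$. Testing the equation with $\jb{u}^{m-2}u\eta^q$ and using \eqref{cut} gives
\[
\fint_{t_0-\tau}^{t_0}\cD\,dt\le cL^n/\tau+c\Phi\le cL^n/\tau.
\]
Lemma~\ref{lem_diss} applies on each interval $(t_0-K^{-j}\tau,t_0)$, $j\ge0$. By iteration, the average of $\cD$ over this interval is at most $cK^{j(m-1)}L^n/\tau$. Therefore
\begin{equation}\label{upper}
\fint_{t_0-\sigma}^{t_0}\cD\,dt\le c\sigma^{1-m}L^n/\tau\quad\text{for }0<\sigma\le\tau.
\end{equation}

Now take $\rho=r$ in \eqref{nondeg} and $\sigma=\min\{\tau,\theta^2s\}$. For $t\in(t_0-\sigma,t_0)$ we get
\[
\cD(t)\ge c^{-1}\omega^{m-2}\la^pr^n=c^{-1}\omega^{m-1}\la^{p-1}r^{n-1}.
\]
Since $\sigma\omega\ge c^{-1}\la^{-C}$, comparison with \eqref{upper} yields
\[
\la^{p-1}\le c\la^{C(m-1)}r^{1-n}L^n/\tau\le c\la^{C(m-1)+\Gamma(q)}.
\]
By the choice of $m$, this proves $\la\le c$.\qed

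\section{Lipschitz approximation}
In this section we assume $q<q_*$ and pass from regular solutions to all weak solutions.

\subsection{Periodic problems}
Let $\TT$ be a flat torus in space and time, and let $a$ satisfy \eqref{coef} on $\TT$. Let $\cX=L^H(\TT,\RR^{1+n})$ be the Musielak--Orlicz space of $H$, and let $\cX'=L^{H^*}(\TT,\RR^{1+n})$ be its dual. We use the following standard facts, see \cite{HH}. Both $H$ and $H^*$ are doubling, so norm and modular convergence agree. We have $L^q\subset\cX\subset L^p$ and $L^{p'}\subset\cX'\subset L^{q'}$. Smooth fields are dense in $\cX'$, by truncation followed by mollification.

For $G=(G_0,\hat G)\in\cX'$ and $(v,\na v)\in\cX$ we write
\[
\cL G=G_0-\dv\hat G,\qquad(G\,|\,v)=\iint_\TT(G_0v+\hat G\cdot\na v)\,dz,\qquad J(v)=(A(z,v),A(z,\na v)).
\]
Convergence of $v$ in $\cX$ refers to $(v,\na v)$. Since $H^*(z,|A(z,\xi)|)\le cH(z,|\xi|)$, the map $J$ is continuous from $\cX$ to $\cX'$.

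\begin{lemma}\label{lem_per}
Let $F$ be a smooth field, $k\in L^\infty(\TT)$ with $k\ge0$, $M\ge0$ and $\pi(y)=(|y|-M)_+\sgn y$. For either sign there is a solution of
\[
\pm v_t+\cL J(v)+k\pi(v)=\cL F\quad\text{on }\TT
\]
such that $v$ and $\na v$ are continuous. It satisfies $|v|\le N$ for every constant $N\ge0$ with $|\cL F|\le N^{p-1}+k(N-M)_+$ on $\TT$.
\end{lemma}

\begin{proof}
By time reversal it suffices to treat the plus sign. Replace $a$ by $a+\ep$ with $0<\ep<1$. The operator is then monotone and coercive on $L^q(W^{1,q})$, so a periodic solution $v_\ep$ exists by \cite[Chapters 2 and 3]{Lions}. Testing with $(v_\ep-N)_+$ and $(-v_\ep-N)_+$ shows that $|v_\ep|\le N$. Hence $v_\ep$ solves \eqref{eq}, with coefficient $a+\ep$ and a right-hand side bounded independently of $\ep$.

By Theorem~\ref{schauder} with $g(s)=(s^{p-2}+s^{q-2})/2$, the solution $v_\ep$ is regular. Proposition~\ref{apriori} bounds $\na v_\ep$ uniformly, and Lemma~\ref{lem_small} shows that $v_\ep$ and $\na v_\ep$ are equicontinuous. We let $\ep\to0$ along a subsequence.
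\end{proof}

\subsection{Approximation of energy pairs}
We call $(u,G)$ an \emph{energy pair} if $(u,\na u)\in\cX$, $G\in\cX'$ and $u_t+\cL G=0$ on $\TT$. The pair is \emph{bounded} if $u$, $\na u$ and $G$ are bounded. The next proof is a form of Minty's argument for linear maximal monotone operators, compare \cite[Chapter 3]{Lions}.

\begin{proposition}\label{prop_app}
Every energy pair $(u,G)$ satisfies $(G\,|\,u)=0$ and is the limit in $\cX\times\cX'$ of bounded energy pairs. Consequently,
\begin{equation}\label{chain}
\iint_\TT\psi(u)\varphi_t\,dz=(G\,|\,\psi'(u)\varphi)
\end{equation}
for $\varphi\in C^\infty(\TT)$ and $\psi\in C^2(\RR)$ with bounded $\psi''$.
\end{proposition}

\begin{proof}
Let $(v,E)$ be a bounded energy pair. Mollify $u$ and $v$ and integrate the time derivative of their product over $\TT$. In the limit this gives $(G\,|\,v)+(E\,|\,u)=0$. In particular $(E\,|\,v)=0$, and hence
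\begin{equation}\label{skew}
(E-G\,|\,v-u)=(G\,|\,u).
\end{equation}

Fix a sign, let $F=J(u)\mp G$, and take smooth fields $F_j\to F$ in $\cX'$. Let $v_j$ be given by Lemma~\ref{lem_per} with $F_j$ and $k=0$. Then $v_j$ and $E_j=\pm(J(v_j)-F_j)$ form a bounded energy pair. The identity $(J(v_j)\,|\,v_j)=(F_j\,|\,v_j)$ shows that $v_j$ is bounded in $\cX$. By \eqref{mono} and \eqref{skew},
\begin{equation}\label{minty}
\begin{split}
c^{-1}\iint_\TT\bigl(H(z,|v_j-u|)+H(z,|\na v_j-\na u|)\bigr)\,dz&\le(J(v_j)-J(u)\,|\,v_j-u)\\
&=\pm(G\,|\,u)+(F_j-F\,|\,v_j-u).
\end{split}
\end{equation}
The last term tends to zero. Since both signs are allowed, we conclude that $(G\,|\,u)=0$. Then \eqref{minty} gives $v_j\to u$ in $\cX$, and so $E_j\to G$ in $\cX'$. Identity \eqref{chain} holds for bounded pairs by mollification, and it passes to the limit.
\end{proof}

\begin{remark}
After multiplication by a cutoff function, each component of a weak solution of the systems in \cite{KKS} gives an energy pair. Thus, for $q<q_*$, those systems may be tested locally with the solution itself.
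\end{remark}

\subsection{Proof of Theorem~\ref{main1}}
Let $U\Subset U'\Subset\Omega_T$ be open, and let $\eta\in C_0^\infty(\Omega_T)$ equal $1$ in $U'$. We multiply $a$ by a cutoff function that equals $1$ on the support of $\eta$, and regard $\Omega_T$ as a subset of a large torus. Then
\[
\tilde u=\eta u,\qquad G=\bigl(A(z,\na u)\cdot\na\eta-u\eta_t-\eta f,\ \eta A(z,\na u)\bigr)
\]
is an energy pair.

\textit{Step 1: Local boundedness.} Assume that $q\le\bar p=p(n+2)/n$. We use the usual De Giorgi iteration, as in \cite[Chapter V]{DB} and \cite{KO2}. By \eqref{chain}, for $k\ge0$ and $\varphi\in C_0^\infty(U')$ with $0\le\varphi\le1$, the function $w=(u-k)_+$ satisfies
\[
\sup_t\int w^2\varphi^q\,dx+\iint|\na w|^p\varphi^q\,dz\le c\iint\bigl(H(z,w|\na\varphi|)+w^2|\varphi_t|+|f|w\varphi\bigr)\,dz.
\]
The same holds for $-u$, and the parabolic Sobolev inequality gives $u\in L^{\bar p}_{\rm loc}$. Let $k\ge1$ and $k_i=k(2-2^{-i})$. Let $Q^i\Subset U'$ be cylinders shrinking geometrically to a smaller cylinder, and set $Y_i=\iint_{Q^i}(u-k_i)_+^q\,dz$. Then $|Q^i\cap\{u>k_{i+1}\}|$ and the right-hand side above at the level $k_{i+1}$ are both at most $cb^iY_i$, for some $b>1$. The Sobolev and H\"older inequalities give
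\[
Y_{i+1}\le(cb^iY_i)^{(1+\frac pn)\frac q{\bar p}+1-\frac q{\bar p}}=(cb^iY_i)^{1+\frac q{n+2}}.
\]
Since $Y_0\to0$ as $k\to\infty$, we have $Y_i\to0$ for large $k$. Repeating this for $-u$ shows that $u$ is locally bounded. As $U'$ is arbitrary, $\tilde u$ is bounded in all cases of the theorem.

\textit{Step 2: Approximation.} Let $F=J(\tilde u)-G$. In $U'$ we have $F=(A(z,u)+f,0)$, which is bounded by some $M_1$. By truncation and mollification we find smooth fields $F_j\to F$ in $\cX'$ with $|\cL F_j|\le M_1$ in $U$. Apply Lemma~\ref{lem_per} with the plus sign, $M=\|\tilde u\|_\infty$ and $k_j=\|\cL F_j\|_\infty\mathbf 1_{\TT\setminus U}$. The solutions satisfy $|v_j|\le M+M_1+1$.

We have $\pi(v_j)v_j\ge0$ and $\pi(v_j)(v_j-\tilde u)\ge0$, so the new term has a favorable sign in the proof of Proposition~\ref{prop_app}. That proof therefore gives $v_j\to\tilde u$ in $\cX$. In $U$ the functions $v_j$ are regular solutions of \eqref{eq} with uniformly bounded right-hand sides. By Proposition~\ref{apriori} and Lemma~\ref{lem_small} they are locally equicontinuous, and $\na v_j$ is bounded in $C^{\gamma,\gamma/2}_{\rm loc}(U)$. Hence $u$ is regular with $\na u\in C^{\gamma,\gamma/2}_{\rm loc}(\Omega_T)$, and Proposition~\ref{apriori} applies to $u$ itself.\qed

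\section{Discontinuity and non-uniqueness}
In this section $p>n$ and $q>q_*$, so that $q>p+\alpha$ and $\Gamma(q)>p-1$. We write $x=(x_1,x')$. We construct a coefficient for which two things cost little energy: keeping a jump from $-1$ to $1$ near the origin, and moving a unit mass through the origin.

\subsection{Initial definitions}
Let $\kappa=(q-\alpha-n)/n$ and $\sigma=q/2-\kappa$. Both are positive, the second because $n\ge2$. Define
\begin{gather*}
N_k=2^{k^2},\qquad L_k=(2^kN_k)^{-1/n},\qquad\Phi_k=2^{-qk/2}N_k^\kappa,\qquad\tau_k=(N_k\Phi_k)^{-1},\\
\Lambda_k=L_k^{n+\alpha-q}=(2^kN_k)^\kappa,\qquad\mu_k=2^{-\sigma k}\Phi_{k-1},\qquad\ell_k=\mu_k^{-1/(p-n)},\qquad r_k=\tau_k^{\beta/\alpha}.
\end{gather*}
Substitution shows that $\Phi_k/\Lambda_k\to0$ and
\begin{equation}\label{rel}
\frac{2^{-qk}\Lambda_k}{\Phi_k}+\frac{\Phi_k}{\Lambda_{k-1}}+\frac{\mu_k}{\Phi_{k-1}}+\frac{2^{-qk}\Phi_k}{\mu_k}+\frac{\mu_k}{\Lambda_k}\le c2^{-\sigma k}.
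\end{equation}
Since $q-\alpha>p>2$, the ratios $\ell_k/L_k$ and $r_k/L_k$ tend to zero. So do $L_{k+1}/L_k$, $\tau_{k+1}/\tau_k$, $\Phi_k/\Phi_{k+1}$ and $\mu_k/\mu_{k+1}$. We use indices $k\ge k_0$, where $k_0$ is so large that these ratios are small for $k\ge k_0-1$. Constants $c$ do not depend on $k$ or $k_0$, and $o(1)$ refers to $k_0\to\infty$. Let
\[
\Omega=(-7L_{k_0},7L_{k_0})^n,\qquad T=7/\Phi_{k_0}.
\]

Let $\vartheta=(n-1+\alpha)/(q-1)<1$. We fix $d\in(\frac{p-n}{p-1},1)$ such that
\begin{equation}\label{gate}
\Phi_k^{1/(q-1)}\ell_k^dr_k^{1-d-\vartheta}\le c2^{-k}.
\end{equation}
This is where the value of $q_*$ enters. Up to a factor $2^{O(k)}$, the left-hand side is $N_k$ raised to the power
\[
\frac\kappa{q-1}-\frac{d\kappa}{p-n}-\frac{\beta(1+\kappa)}\alpha(1-d-\vartheta).
\]
At $d=\frac{p-n}{p-1}$ this power equals $-\frac{\beta(1+\kappa)}{(p-1)(q-1)}(\Gamma(q)-p+1)<0$. Thus \eqref{gate} holds for a slightly larger $d$.

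\textit{The gates.} Construct the symmetric self-similar Cantor set of dimension $d$ in $[L_k,L_k+\ell_k]$, and stop at a generation whose intervals have length at most $r_k$. Let $P_k$ be the union of these intervals and their reflections about $0$. Let $\phi_k$ be the odd Lipschitz function with $\phi_k(\pm\infty)=\pm1$ whose derivative is a multiple of $\mathbf 1_{P_k}$. Counting intervals gives
\begin{equation}\label{cantor}
\int_I\phi_k'\,dx_1\le c\min\{1,(|I|/\ell_k)^d\},\qquad|\{\dist(\cdot,P_k)\le\rho\}|\le c(\rho+\ell_k^d\rho^{1-d})
\end{equation}
for all intervals $I$ and all $\rho\ge r_k$.

\textit{The bursts.} We define nested sets $C_k$, each a union of $N_k$ non-overlapping closed intervals of length $\tau_k$. Let $C_{k_0}=[3/\Phi_{k_0},4/\Phi_{k_0}]$. To get $C_{k+1}$, divide each of the $N_k$ intervals into $N_{k+1}/N_k$ equal parts, and keep from each part the concentric interval of length $\tau_{k+1}$. Then $|C_k|=1/\Phi_k$. The functions $\psi_k(t)=\Phi_k|C_k\cap(0,t)|$ increase from $0$ to $1$, and
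\begin{equation}\label{psik}
|\psi_{k+1}-\psi_k|\le N_{k+1}^{-1}\mathbf 1_{C_k}.
\end{equation}

\textit{The coefficient.} Let
\begin{gather*}
Z=(\{0\}\times\RR)\cup\bigcup_{k\ge k_0}P_k\times\{t:\dist(t,C_k)\ge\tau_k\},\\
\Delta(x_1,t)=\inf_{(y,s)\in Z}\bigl(|x_1-y|^\alpha+|t-s|^\beta\bigr).
\end{gather*}
Let $h$ be the product of $|x'|^{q-3/2}$ and a cutoff function that equals $1$ on $[-7,7]^n$ and vanishes outside $[-8,8]^n$. Since $q-\frac32>\alpha$, we have $h\in C^\alpha(\RR^n)$. We set $a=a_1+a_2$, where
\[
a_1(x,t)=\bigl(\Delta(x_1,t)-(2|x'|)^\alpha\bigr)_+,\qquad a_2(x)=\sum_{k\ge k_0}\mu_kL_k^{q-n}h(x/L_k).
\]
As $\mu_kL_k^{q-n}=L_k^\alpha\mu_k/\Lambda_k$, the series converges in $C^\alpha$ by \eqref{rel}. Thus $a$ satisfies \eqref{coef} in $\Omega_T$. Moreover $a\le c|x|^\alpha$, and $a_2>0$ in $\Omega\cap\{x'\ne0\}$.

\subsection{Construction of the jump}
For a function $\phi$ on $\RR$ let $\mathcal S\phi(x)=\frac12\int_{-1}^1\phi(x_1+s|x'|)\,ds$. Fix a cutoff function $\zeta$ with $\zeta=1$ on $[0,2]$ and $\zeta=0$ on $[3,\infty)$, and let
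\[
v_k=\mathcal S\sgn+\zeta(|x'|/L_k)\,\mathcal S(\phi_k-\sgn).
\]
The function $v_k$ is Lipschitz, odd in $x_1$ and bounded by $1$. It equals $\mathcal S\phi_k$ for $|x'|\le2L_k$, and $\sgn x_1$ for $|x_1|\ge|x'|+2L_k$. It equals $\mathcal S\sgn$ outside $[-5L_k,5L_k]^n$. The first two properties show that
\begin{equation}\label{spt}
\na v_k=0\quad\text{where }\dist(x_1,P_k)>2|x'|.
\end{equation}
Our boundary datum is $g=v_{k_0}$.

For non-decreasing $\phi$ we have $|\na\mathcal S\phi|\le c|x'|^{-1}(\phi(x_1+|x'|)-\phi(x_1-|x'|))$. With \eqref{cantor} this gives
\[
\int_\RR|\na v_k|\,dx_1\le c,\qquad|\na v_k|\le c|x'|^{-1}\min\{1,(|x'|/\ell_k)^d\}.
\]
Since $(1-d)(p-1)<n-1<p-1$, it follows that $\int|\na v_k|^p\,dx\le c\ell_k^{n-p}=c\mu_k$. Similarly,
\[
\int h(x/L_i)|\na v_k|^q\,dx\le cL_i^{3/2-q}\int_{|x'|\le cL_i}|x'|^{-1/2}\,dx'\le cL_i^{n-q}.
\]
For $i>k$ the left-hand side vanishes by \eqref{spt}. Summing over $i\le k$ we obtain
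\begin{equation}\label{vk}
\int\bigl(|\na v_k|^p+a_2|\na v_k|^q\bigr)\,dx\le c\mu_k.
\end{equation}

\begin{lemma}\label{lem_jump}
There are numbers $\ep_j>0$ tending to zero with the following property. For $j>k_0$, let $w_j\in g+L^q(0,T;W^{1,q}_0(\Omega))$ solve \eqref{eq} and \eqref{data} with $f=0$ and with the coefficient
\[
a^j=a_1\mathbf 1_{\{|x_1|>4L_j\}}+a_2+\ep_j.
\]
Then $\iint_{\Omega_T}(|\na w_j|^p+a^j|\na w_j|^q)\,dz=o(1)$, uniformly in $j$.
\end{lemma}

\begin{proof}
Let $\xi_k(t)=\min\{1,(2-\dist(t,C_k)/\tau_k)_+\}$ for $k\ge k_0$, and let $\xi_{k_0-1}=1$. Then $\xi_{k-1}=1$ on the support of $\xi_k$, and the support of $\xi_k$ in $(0,T)$ has measure at most $c/\Phi_k$. The convex combination
\[
V_j=\sum_{k=k_0}^{j-1}(\xi_{k-1}-\xi_k)v_k+\xi_{j-1}v_j
\]
is Lipschitz and equals $g$ on the parabolic boundary.

If $\xi_k(t)<1$, then $P_k\times\{t\}\subset Z$, and so $a_1\na v_k=0$ at time $t$ by \eqref{spt}. If $|x_1|>4L_j$ and $\na v_j\ne0$, then $|x_1|\le2|x'|$, and so $a_1=0$. Hence $a_1$ does not contribute to the energy of $V_j$. Choose $\ep_j\le2^{-j}$ with $\ep_j\iint|\na V_j|^q\,dz\le2^{-j}$. By convexity, \eqref{vk} and \eqref{rel},
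\begin{equation}\label{Vj}
\iint_{\Omega_T}\bigl(|\na V_j|^p+a^j|\na V_j|^q\bigr)\,dz\le c\sum_{k\ge k_0}\frac{\mu_k}{\Phi_{k-1}}+2^{-j}=o(1).
\end{equation}

We have $\pa_tV_j=\dv F_j$ with
\[
F_j=e_1\sum_{k=k_0}^{j-1}\xi_k'(t)\int_{-\infty}^{x_1}(v_{k+1}-v_k)(y,x')\,dy.
\]
By oddness, the $k$th term vanishes outside $[-5L_k,5L_k]^n$. It is bounded by $cL_k/\tau_k$, and different terms are nonzero at different times. On this cube $a^j\ge\mu_kL_k^{q-n}(|x'|/L_k)^{q-3/2}$. Since $\frac{q-3/2}{q-1}<n-1$, we get
\begin{equation}\label{Fj}
\begin{split}
\iint_{\Omega_T}(a^j)^{-\frac1{q-1}}|F_j|^{q'}\,dz&\le c\sum_{k\ge k_0}\frac{L_k^n}{\Phi_k}\Bigl(\frac{L_k}{\tau_k}\Bigr)^{q'}(\mu_kL_k^{q-n})^{-\frac1{q-1}}\\
&=c\sum_{k\ge k_0}\Bigl(\frac{2^{-qk}\Phi_k}{\mu_k}\Bigr)^{\frac1{q-1}}=o(1).
\end{split}
\end{equation}
Let $A^j$ be the vector field with coefficient $a^j$. Testing the equation with $w_j-V_j$ gives
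\[
\iint_{\Omega_T}A^j(z,\na w_j)\cdot\na(w_j-V_j)\,dz\le\iint_{\Omega_T}F_j\cdot\na(w_j-V_j)\,dz.
\]
The claim follows from Young's inequality, \eqref{Vj} and \eqref{Fj}.
\end{proof}

\subsection{Construction of the flux}
The function
\[
R(x_1)=\min\Bigl\{|x_1|,\ \inf_{k\ge k_0}\bigl(\dist(x_1,P_k)+r_k\bigr)\Bigr\}
\]
is even, $1$-Lipschitz and positive for $x_1\ne0$. Let $\varrho$ be a smooth probability density on $\RR^{n-1}$ supported in $\{|x'|\le\frac18\}$. The field
\[
b(x)=R^{1-n}\varrho(x'/R)\Bigl(1,\frac{R'}{R}x'\Bigr)
\]
is divergence free in $\{x_1\ne0\}$, and its first component satisfies $\int b_1\,dx'=1$.

Fix a smooth even cutoff function $\eta$ with $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac13,\infty)$. For $x_1\ne0$ let
\[
\psi(x_1,t)=\psi_{k_0}(t)+\sum_{k\ge k_0}\eta(x_1/L_k)(\psi_{k+1}(t)-\psi_k(t)),\qquad U=b_1\pa_1\psi,\qquad G=b\,\pa_t\psi.
\]
Then $U_t=\dv G$ in $\{x_1\ne0\}$. In $\Omega$, the function $\psi$ is a convex combination of the $\psi_k$. The weight of $\psi_k$ equals $1$ for $L_k/3\le|x_1|\le L_{k-1}/4$, and it vanishes unless $L_k/4\le|x_1|\le L_{k-1}/3$.

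\begin{lemma}\label{lem_flux}
We have $a>0$ where $G\ne0$, and the function
\[
\mathcal C=a^{-\frac1{q-1}}|G|^{q'}\mathbf 1_{\{G\ne0\}}+|\na U|^p+|x|^\alpha|\na U|^q
\]
satisfies $\iint_{\Omega_T}\mathcal C\,dz=o(1)$.
\end{lemma}

\begin{proof}
Suppose that $G(x,t)\ne0$, and let $(y,s)\in Z$. If $y=0$, or if $y\in P_k$ and $|x_1-y|\ge r_k$, then $|x_1-y|\ge R/2$. If $y\in P_k$ and $|x_1-y|<r_k$, then $\psi(x_1,\cdot)=\psi_k$. In this case $t\in C_k$, and so $|t-s|^\beta\ge\tau_k^\beta=r_k^\alpha\ge(R/2)^\alpha$. Hence $\Delta\ge(R/2)^\alpha$. Since $|x'|\le R/8$, we conclude that $a(x,t)\ge c^{-1}R^\alpha$.

Where the weight of $\psi_k$ is nonzero we have $R\ge c^{-1}(\dist(x_1,P_k)+r_k)$. Integration in $x'$ and $t$ therefore gives
\[
\iint_{\Omega_T\cap\{G\ne0\}}a^{-\frac1{q-1}}|G|^{q'}\,dz\le c\sum_{k\ge k_0}\Phi_k^{\frac1{q-1}}\int_{-L_{k-1}}^{L_{k-1}}(\dist(x_1,P_k)+r_k)^{-\vartheta}\,dx_1.
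\]
We split the last integral according to the dyadic size $\rho$ of $\dist(x_1,P_k)+r_k$. There are at most $ck^2$ sizes, all between $r_k$ and $cL_{k-1}$. By \eqref{cantor}, each contributes at most
\[
c(\rho^{1-\vartheta}+\ell_k^d\rho^{1-d-\vartheta})\le c(L_{k-1}^{1-\vartheta}+\ell_k^dr_k^{1-d-\vartheta}).
\]
Since $L_{k-1}^{1-\vartheta}=\Lambda_{k-1}^{-1/(q-1)}$, the sum over $k$ is $o(1)$ by \eqref{rel} and \eqref{gate}.

The function $U$ is supported in the sets where $L_k/4\le|x_1|\le L_k/3$, $|x|\le L_k$ and $t\in C_k$. There $R$ is comparable to $L_k$, and \eqref{psik} gives $|\na U|\le cN_{k+1}^{-1}L_k^{-n-1}\le c2^{-k}/L_k$. As $L_k^{n-p}\le\ell_k^{n-p}=\mu_k$, we obtain from \eqref{rel} that
\[
\iint_{\Omega_T}\bigl(|\na U|^p+|x|^\alpha|\na U|^q\bigr)\,dz\le c\sum_{k\ge k_0}\frac{\mu_k+2^{-qk}\Lambda_k}{\Phi_k}=o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main2}}
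\textit{Step 1: Two limits.} Let $w_j$ be as in Lemma~\ref{lem_jump}, and let $\tilde w_j$ solve the same problem with the coefficient $a+L_j^\alpha$. These coefficients are bounded away from zero, so the solutions exist by \cite[Chapter 2]{Lions}. They are bounded by $1$ by the maximum principle. Testing with $w_j-g$ and $\tilde w_j-g$ bounds their energies uniformly in $j$. In particular the fluxes are bounded in $L^{q'}(\Omega_T)$. By \cite[Corollary 4]{Simon}, along a subsequence $w_j\to w$ and $\tilde w_j\to\tilde w$ in $L^s(\Omega_T)$ for every $s<\infty$.

Let $\Omega'=\Omega\cap\{x_1\ne0,\ x'\ne0\}$ and $0\le\varphi\in C_0^\infty(\Omega')$. On the support of $\varphi$ the coefficients converge uniformly to $a$ and have a positive lower bound, so $\na w_j$ is bounded in $L^q$ there. We test the difference of the equations for $w_i$ and $w_j$ with $\varphi(w_i-w_j)$. By \eqref{mono},
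\[
\sup_{0\le t\le T}\int\varphi|w_i-w_j|^2\,dx+\iint_{\Omega_T}\varphi|\na w_i-\na w_j|^p\,dz\to0\quad\text{as }i,j\to\infty.
\]
Since $|\Omega\setminus\Omega'|=0$ and $|w_j|\le1$, we get $w_j\to w$ in $C([0,T];L^2(\Omega))$. Along a further subsequence $\na w_j\to\na w$ almost everywhere. So the fluxes converge weakly in $L^{q'}$ to $A(z,\na w)$, and $w$ has finite energy by Fatou's lemma. The same argument applies to $\tilde w$. Thus $w$ and $\tilde w$ are bounded weak solutions satisfying \eqref{data}. By Lemma~\ref{lem_jump},
\begin{equation}\label{small}
\iint_{\Omega_T}H(z,|\na w|)\,dz=o(1).
\end{equation}

\textit{Step 2: An identity for the jump.} For $j>k_0$ let $D_j=\Omega_T\cap\{|x_1|>L_j/2\}$ and
\[
m_j(u)=\int_0^T\!\!\int\psi_j'(t)\,b_1(L_j/2,x')\bigl(u(L_j/2,x',t)-u(-L_j/2,x',t)\bigr)\,dx'\,dt.
\]
This is an average with respect to a probability measure. By H\"older's inequality,
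\begin{equation}\label{mj}
|m_j(u)|^q\le c\,\frac{\Phi_j}{\Lambda_j}\iint_{B_{L_j}\times C_j}L_j^\alpha|\na u|^q\,dz.
\end{equation}
In $D_j$ the field $G$ is bounded, and $U$ is a Lipschitz function with compact support. On the faces $x_1=\pm7L_{k_0}$ we have $g=\pm1$ on the support of $G$, and $G$ vanishes near the other faces of $\Omega$. We integrate $G\cdot\na w$ by parts, use $\dv G=U_t$, and test the equation of $w$ with $U$. This gives
\begin{equation}\label{ident}
\iint_{D_j}\bigl(G\cdot\na w+A(z,\na w)\cdot\na U\bigr)\,dz=2-m_j(w).
\end{equation}
The same identity holds for $\tilde w_j$, with its own coefficient.

\textit{Step 3: The solution $w$ is discontinuous.} The integrand in \eqref{ident} is at most $c(H(z,|\na w|)+\mathcal C)$ in absolute value. By \eqref{small} and Lemma~\ref{lem_flux}, we can fix $k_0$ so that
\begin{equation}\label{one}
\iint_{\Omega_T}\bigl|G\cdot\na w+A(z,\na w)\cdot\na U\bigr|\,dz\le1.
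\end{equation}
Then $m_j(w)\ge1$ for all $j$. If $w$ were continuous in $\Omega_T$, uniform continuity near $\{0\}\times C_{k_0}$ would give $m_j(w)\to0$. By \eqref{mj}, the same would follow from $\na w\in L^q_{\rm loc}(\Omega_T)$. So $w$ has neither property.

\textit{Step 4: The solutions differ.} The integrals of $L_j^\alpha|\na\tilde w_j|^q$ are bounded, so \eqref{mj} gives $m_j(\tilde w_j)\to0$. We pass to the limit in \eqref{ident} for $\tilde w_j$. On a fixed set $D_i$, the fields $G$ and $\na U$ are bounded and weak convergence applies. In $D_j$ we have $a+L_j^\alpha\le c|x|^\alpha$. By H\"older's inequality, the energy bound and $\mathcal C\in L^1(\Omega_T)$, the contribution of $D_j\setminus D_i$ tends to zero as $i\to\infty$, uniformly in $j>i$. Hence
\[
\iint_{\Omega_T}\bigl(G\cdot\na\tilde w+A(z,\na\tilde w)\cdot\na U\bigr)\,dz=2.
\]
Comparison with \eqref{one} shows that $\tilde w\ne w$.\qed

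\end{document}
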